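\documentclass[11pt]{amsart}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\kk}{{\bf k}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\pspec}{\operatorname{pspec}}
\newcommand{\Fract}{\operatorname{Fract}}

\begin{document}

\title[Generic spectra of quantized affine spaces]{Poisson structures and generic spectra of quantized affine spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Poisson algebra, quantized algebra, orbit method}

\begin{abstract}
Kontsevich's formality theorem attaches a Poisson bracket to every graded or filtered deformation $A$ of a polynomial ring. It is shown that the center of the quotient division ring of $A$ is isomorphic to the field of rational Casimirs of this bracket, and that the normal elements of $A$ correspond to the Poisson normal elements. As a result, the prime spectrum of $A$ is homeomorphic to the Poisson spectrum outside countably many closed sets. Finitely many closed sets do not suffice.
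\end{abstract}

\maketitle

\section*{Introduction}

The primitive spectrum of a quantized coordinate ring is conjectured to be a topological quotient of the classical variety \cite[II.10.12]{BrGo}. Goodearl \cite{Good} sharpened this: for generic parameters, the prime spectrum should be homeomorphic to the Poisson spectrum of a suitable semiclassical limit. The model is Mathieu's theorem for solvable Lie algebras \cite{Mat}. Results of this kind have been proved for quantum affine spaces \cite{GoLe1,GoLe2}, for quantum symplectic and Euclidean spaces \cite{Oh} and for quantum $SL_3$ \cite{Fry}; see also \cite{BrGo2,Yak}. Each of them treats one family, through its defining relations and a torus action.

This paper determines how much of the conjecture holds generically with no such structure. Let $A$ be \emph{any} generic flat deformation, graded or filtered, of a polynomial ring in $n$ variables. Kontsevich's formality theorem attaches to $A$ a Poisson bracket on affine $n$-space, and we prove the following.
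\begin{itemize}
\item[(a)] The monoids of normal elements and of Poisson normal elements are isomorphic modulo scalars (Theorem 2.3).
\item[(b)] The center of $\Fract A$ is isomorphic to the field of rational Casimirs (Theorem 3.3).
\item[(c)] After countably many proper closed sets are removed, the prime spectrum is homeomorphic to the Poisson spectrum, and the space of rational ideals is a topological quotient of affine space. The dimensions of corresponding rational factors agree (Theorem 4.2, Corollary 4.3).
\end{itemize}

For enveloping algebras, (a) and (b) go back to Duflo \cite{Duf} and to Rentschler and Vergne \cite{ReVe}. Their arguments use the locally finite adjoint action, which has no counterpart for a nonlinear bracket. For general brackets, Kontsevich \cite[\S8]{Kon} identified the center of the formal quantization with the formal Casimirs; see also \cite{MaTo,CFT}. Applied to rational functions, his theorem compares two fields of formal series. Our task is to show that it matches the \emph{rational} elements on the two sides. We adjoin a variable that makes a normal element central, as one does for semi-invariants in Lie theory, using the Poisson polynomial rings of \cite{Oh}. We then prove a rationality criterion in the spirit of \cite{HiMa}. The use of formality to compare quadratic algebras with quadratic brackets follows the program of Bondal \cite{Bon}.

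We do not prove the full conjecture. The removed closed sets contain the most degenerate ideals, and we do not show that the rational ideals in (c) are primitive when the Dixmier--Moeglin equivalence is unknown. However, in this generality the homeomorphism need not exist on any nonempty open set (Remark 4.4).

Section 1 defines the algebras and their Poisson structures. Section 2 treats normal elements, and Section 3 treats centers. The spectra are compared in Section 4.

\medskip
Throughout, $K=\C((\hbar))$ and $\kk=\bigcup_m\C((\hbar^{1/m}))$ is its algebraic closure. We write $S=\C[x_1,\dots,x_n]$ and $L=\Fract S$. Each $x_i$ has a degree $d_i\geq1$, and $S_m$ is the space of polynomials of degree at most $m$. An element $c$ of a Poisson algebra is a \emph{Casimir} if $\{c,-\}=0$, and $Z_p$ denotes the ring of Casimirs. A nonzero $g$ is \emph{Poisson normal} if it divides every $\{g,a\}$. A prime ideal is \emph{rational} if the center of the quotient ring of its factor algebra is $\kk$; for a prime Poisson ideal one uses $Z_p$ instead. Any finite set of data over $\kk$ is defined over $K$ after $\hbar$ is replaced by one of its roots. We make this replacement without comment.

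\section{Quantized affine spaces}

\begin{defn}
Let $*$ be a unital associative $\C[[\hbar]]$-bilinear product on $\mathcal A=\bigcup_mS_m[[\hbar]]$ such that
$$a*b\equiv ab \pmod \hbar,\qquad S_l*S_m\subseteq S_{l+m}[[\hbar]].$$
The $\kk$-algebra $A=\mathcal A\otimes_{\C[[\hbar]]}\kk$ is called a \emph{quantized affine $n$-space}. It is filtered by $A_m=S_m\otimes\kk$.
\end{defn}

\noindent{\bf Examples.} The algebras $K_{n,\Gamma}^{P,Q}$ of \cite{Oh} are of this form when their parameters lie in $\exp(\hbar\C)$. More generally, take a flat family of graded algebras over an irreducible variety, with $S$ as one fiber. Restricting to a general arc through that fiber shows that the generic member is a quantized affine space.

Next let $B$ be a filtered complex algebra with $\operatorname{gr}B=S$. This covers enveloping algebras and all iterated differential operator rings $\C[x_1][x_2;\delta_2]\cdots[x_n;\delta_n]$. Identify $B$ with $S$ as a filtered space, and write its product as $\sum m_j$, where $m_j$ lowers degrees by $j$. Then $*=\sum\hbar^jm_j$ gives $A\cong B\otimes\kk$.

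Any embedding of a countable subfield of $\C$ into $\kk$ extends to an isomorphism $\C\cong\kk$. So our results may be read as results on these complex algebras themselves.

\begin{lem}
$A$ is a noetherian domain and $\deg(a*b)=\deg a+\deg b$.
\end{lem}
\begin{proof}
The algebra $\operatorname{gr}A$ has a lattice over the valuation ring of $\kk$ whose reduction is $S$. Hence it is a domain. Let $I$ be a graded one-sided ideal of $\operatorname{gr}A$. In each degree $I$ meets the lattice in a direct summand, and the reductions form an ideal of $S$. By Nakayama's lemma, lifts of finitely many generators of that ideal generate $I$. So $\operatorname{gr}A$ is noetherian, and so is $A$.
\end{proof}

Let $R$ be a localization of $S$, or a Laurent polynomial ring over one. Its basic derivations are the $\partial/\partial x_i$ and, for each Laurent variable $t$, the derivation $t\,\partial/\partial t$. Let $\pi=\{\cdot,\cdot\}$ be a Poisson bracket whose coefficients in these derivations lie in $\hbar R[[\hbar]]$.

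Kontsevich's formulas are sums over graphs. Each vertex labelled by $\pi$ carries a coefficient of $\pi$ and emits two edges. The edges apply the two corresponding derivations to whatever sits at their targets. The formulas are invariant under linear changes of coordinates. We need the following facts.

\begin{thm}[{\cite[\S\S2, 6, 8]{Kon}, \cite[Theorem 1.2]{MaTo}}]
The graph formulas define a unital associative product $a*b=ab+\frac12\{a,b\}+\cdots$ on $R[[\hbar]]$, an operator $U(a)=a+\cdots$ on $R[[\hbar]]$, and a linear map $U^1(\xi)=\xi+\cdots$ from vector fields to operators. The omitted terms have more vertices labelled by $\pi$ than those shown. Moreover:
\begin{itemize}
\item[(a)] $U(a)*b-b*U(a)=U^1(\{a,-\})(b)$ for all $a,b$;
\item[(b)] $U(ab)=U(a)*U(b)$ if $a$ and $b$ are Casimirs.
\end{itemize}
\end{thm}

These identities come from relations among the weights of graphs; for (b) see also \cite[\S4.1]{CaRo}. Hence they hold for our rings $R$ as they do for smooth functions.

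\begin{prop}
Every product as in Definition 1.1 is isomorphic, by a filtered isomorphism congruent to the identity modulo $\hbar$, to the Kontsevich product of a Poisson bracket $\pi$ with
\begin{equation}
\{x_i,x_j\}\in\hbar S_{d_i+d_j}[[\hbar]].
\end{equation}
\end{prop}
\begin{proof}
Kontsevich's $L_\infty$-morphism is $GL_n$-equivariant. So it maps polyvector fields of polynomial degree at most $0$ to Hochschild cochains of polynomial degree at most $0$. It is a quasi-isomorphism on these parts, because the Hochschild--Kostant--Rosenberg theorem for $S$ holds in each degree. It therefore induces a bijection on gauge classes of Maurer--Cartan elements over $\hbar\C[[\hbar]]$ \cite[\S4]{Kon}.
\end{proof}

We call $S_\kk=\kk[x_1,\dots,x_n]$, with the bracket $\pi$, the Poisson algebra \emph{attached} to $A$. From now on $*$ is the Kontsevich product of $\pi$.

The coefficient of $\hbar$ in $\pi$ is the semiclassical limit. The higher terms cannot be dropped: the relation $xy=e^{\hbar^2}yx$ has semiclassical limit zero. On the other hand, every complex bracket $\pi_1$ with $\deg\{x_i,x_j\}\le d_i+d_j$ has a quantization with $\pi=\hbar\pi_1$, namely Kontsevich's.

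An element of $L[[\hbar]]$ that is nonzero modulo $\hbar$ is invertible for both products; we call it a \emph{unit}. Thus $(L((\hbar)),*)$ is a division ring containing $\Fract(\mathcal A)$. Likewise $L((\hbar))$, with its commutative product, is a Poisson field containing $K(x_1,\dots,x_n)$.

\begin{lem}
$U$ restricts to an isomorphism from $Z_p(L((\hbar)))$ onto the center of $(L((\hbar)),*)$. An element that commutes with $x_1,\dots,x_n$ is central.
\end{lem}
\begin{proof}
The operator $U$ is bijective, and by Theorem 1.3 it maps Casimirs multiplicatively into the center. Suppose that $U(c)$ commutes with every $x_i$, and set $\xi=\{c,-\}$. Then $U^1(\xi)(x_i)=0$ for all $i$. If $\xi\neq0$, its lowest coefficient in $\hbar$ would kill every $x_i$, which is impossible. So $c$ is a Casimir.
\end{proof}

\section{Poisson polynomial rings and normal elements}

Let $\lambda=\sum_{j\geq1}\lambda_j\hbar^j$ be a Poisson derivation of $L[[\hbar]]$, where the $\lambda_j$ are vector fields with coefficients in $L$. By \cite[Theorem 1.1]{Oh}, the rule
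$$\{t,a\}=\lambda(a)t\qquad(a\in L)$$
extends $\pi$ to $L[t^{\pm1}][[\hbar]]$.

Apply Theorem 1.3 to this bracket. Its coefficients do not involve $t$, and each new vertex emits an edge $t\,\partial/\partial t$. Hence $*$ and $U$ preserve the degree in $t$, and on $L[[\hbar]]$ they agree with the old $*$ and $U$. Define operators $\Phi_\lambda$ and $\tau_\lambda$ on $L[[\hbar]]$ by
$$U(at^{-1})=\Phi_\lambda(a)*t^{-1},\qquad t^{-1}*a=\tau_\lambda(a)*t^{-1}.$$

\begin{lem}
Both $\Phi_\lambda$ and $\tau_\lambda$ are congruent to the identity modulo $\hbar$, and their coefficients of $\hbar^j$ depend on $\lambda$ only through $\lambda_1,\dots,\lambda_j$.
\begin{itemize}
\item[(a)] Let $R$ be a localization of $S$. If $\tau_\lambda(x_i)\in R[[\hbar]]$ for all $i$, then $\Phi_\lambda$ maps $R[[\hbar]]$ onto itself.
\item[(b)] We have $\lambda(x_i)\in S_{d_i}[[\hbar]]$ for all $i$ if and only if $\tau_\lambda(x_i)\in S_{d_i}[[\hbar]]$ for all $i$. In that case $\Phi_\lambda$ and $\tau_\lambda$ map each $S_m[[\hbar]]$ onto itself.
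\end{itemize}
\end{lem}
\begin{proof}
Set $\rho(a)=(a*t^{-1})t=a+\frac12\lambda(a)+\cdots$. Then
$$\Phi_\lambda(a)=\rho^{-1}\big(U(at^{-1})t\big),\qquad \tau_\lambda(a)=\rho^{-1}\big((t^{-1}*a)t\big)=a-\lambda(a)+\cdots,$$
where the omitted terms have total degree at least two in $\pi$ and $\lambda$. These are series of differential operators whose coefficients are polynomials in the derivatives of the coefficients of $\pi$ and $\lambda$. This gives the first assertion.

So $\Phi_\lambda^{\pm1}$ and $\tau_\lambda^{\pm1}$ preserve $R[[\hbar]]$ when the coefficients of $\lambda$ lie in $R[[\hbar]]$. By (1.1), they preserve $S_m[[\hbar]]$ when $\lambda(x_i)\in S_{d_i}[[\hbar]]$ for all $i$.

Finally, the coefficient of $\hbar^j$ in $\tau_\lambda(x_i)$ is $-\lambda_j(x_i)$ plus an expression in $\pi$ and $\lambda_1,\dots,\lambda_{j-1}$. By induction on $j$, either condition on the $\tau_\lambda(x_i)$ implies the same condition on the $\lambda(x_i)$.
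\end{proof}

For a unit $g$, the derivation $\lambda_g=g^{-1}\{g,-\}$ is a Poisson derivation divisible by $\hbar$. Set
$$\Psi(g)=\Phi_{\lambda_g}(g).$$

\begin{prop}
$\Psi$ is a bijection of the set of units. If $g$ is a unit and $\lambda=\lambda_g$, then
\begin{align}
a*\Psi(g)&=\Psi(g)*\tau_\lambda(a)&&\text{for all }a\in L[[\hbar]],\\
\Phi_\lambda(cg)&=U(c)*\Psi(g)&&\text{for all }c\in Z_p(L((\hbar))).
\end{align}
\end{prop}
\begin{proof}
Write $g=\sum g_j\hbar^j$. Since $\hbar$ divides $\pi$, the coefficient $\lambda_j$ depends only on $g_0,\dots,g_{j-1}$. By Lemma 2.1, the coefficient of $\hbar^j$ in $\Psi(g)$ is $g_j$ plus a function of $g_0,\dots,g_{j-1}$. Hence $\Psi$ is bijective.

The element $gt^{-1}$ is a Casimir of the extended bracket. Therefore $U(gt^{-1})=\Psi(g)*t^{-1}$ is central, which gives (2.1). Since $\lambda(c)=0$, the element $c$ is also a Casimir of the extended bracket. Theorem 1.3(b), applied to $c$ and $gt^{-1}$, gives (2.2).
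\end{proof}

\begin{thm}
$\Psi$ induces a degree-preserving isomorphism from the monoid of Poisson normal elements of $S_\kk$ onto the monoid of nonzero normal elements of $A$, both taken modulo $\kk^\times$.
\end{thm}
\begin{proof}
After scaling, all the elements considered are units lying in $\mathcal A$. Note that $\Psi(\gamma g)=\gamma\Psi(g)$ for $\gamma\in\C[[\hbar]]^\times$.

Let $g$ be Poisson normal. By (1.1), $\lambda_g(x_i)\in S_{d_i}[[\hbar]]$. By Lemma 2.1(b), $\Psi(g)$ lies in $\mathcal A$ and has the same degree as $g$. It is normal by (2.1).

Conversely, let $G$ be normal, and write $G=\Psi(g)$ and $\lambda=\lambda_g$. By (2.1) and Lemma 1.2,
$$\tau_\lambda(x_i)=G^{-1}*x_i*G\in S_{d_i}[[\hbar]].$$
By Lemma 2.1(b), $g=\Phi_\lambda^{-1}(G)$ and all $\lambda(x_i)$ are polynomials. So $g$ is Poisson normal.

It remains to treat products. Let $g_1,g_2$ be Poisson normal. Irreducible factors of Poisson normal elements are Poisson normal. The bracket of two non-associate irreducible ones is divisible by their product, and the quotient is a scalar by (1.1). Hence $\{g_1,g_2\}$ is a scalar multiple of $g_1g_2$.

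Extend $\pi$ to $L[t_1^{\pm1},t_2^{\pm1}][[\hbar]]$ by declaring $g_1t_1^{-1}$ and $g_2t_2^{-1}$ to be Casimirs. Then $\{t_i,a\}=\lambda_{g_i}(a)t_i$, and $\{t_1,t_2\}$ is a scalar multiple of $t_1t_2$. Set $u=t_1t_2$. On elements involving only $t_1$, only $t_2$, or only $u$, the graph formulas reduce to the one-variable formulas for $\lambda_{g_1}$, $\lambda_{g_2}$ and $\lambda_{g_1g_2}$ respectively. Since $\Psi(g_2)*t_2^{-1}$ is central, Theorem 1.3(b) gives
$$\Psi(g_1g_2)*u^{-1}=\Psi(g_1)*t_1^{-1}*\Psi(g_2)*t_2^{-1}=\Psi(g_1)*\Psi(g_2)*t_2^{-1}*t_1^{-1}.$$
The graph formulas do not raise the degree in the $x_i$. So $t_2^{-1}*t_1^{-1}$ is a scalar multiple of $u^{-1}$, and the proof is complete.
\end{proof}

\section{The center of the quotient division ring}

The first two lemmas concern commutative rings only.

\begin{lem}
Let $c\in\C(y_1,\dots,y_N)[[\hbar]]$ and $F_i=\C(y_j\mid j\neq i)$. Suppose that for each $i$ there are $P_i,Q_i\in F_i[[\hbar]][y_i]$ with $Q_i\neq0$ and $Q_ic=P_i$. Then $c\in K(y_1,\dots,y_N)$.
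\end{lem}
\begin{proof}
We use induction on $N$, the case $N=1$ being the hypothesis. For all but countably many $a\in\C$, we may substitute $y_N=a$ in $c$ and in the $P_i,Q_i$ with $i<N$, and these $Q_i$ remain nonzero. The resulting series $c_a$ lies in $K'=K(y_1,\dots,y_{N-1})$ by induction.

Let $M$ bound the degrees of $P_N$ and $Q_N$, and choose $2M+1$ such values $a$. The equations $Q(a)c_a=P(a)$ are linear over $K'$ in the coefficients of two polynomials $P,Q$ of degree at most $M$. They have the nonzero solution $(P_N,Q_N)$ over the larger field $F_N((\hbar))$. So they have a nonzero solution $(P,Q)$ over $K'$, and necessarily $Q\neq0$. The polynomial $PQ_N-P_NQ$ has degree at most $2M$ and has $2M+1$ roots, so it vanishes. Hence $c=P/Q$.
\end{proof}

\begin{lem}
Let $T$ be a complex polynomial ring whose variables have positive degrees, and let $0\neq b\in T$ be homogeneous. Let $c\in T[b^{-1}][[\hbar]]$ have all its coefficients homogeneous of degree $0$. Suppose that for every height one prime $\mathfrak p$ of $T$ there is $g\in T_{\mathfrak p}[[\hbar]]$, nonzero modulo $\hbar$, with $gc\in T_{\mathfrak p}[[\hbar]]$. Then $c\in\Fract(T\otimes K)$.
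\end{lem}
\begin{proof}
Replace each variable of degree $d$ by the $d$th power of a new variable. The hypotheses persist, and the conclusion descends by taking invariants under the resulting finite group. So we may assume that all variables $y_1,\dots,y_N$ have degree one. After a linear change, $b$ contains each $y_i^{\deg b}$ with a nonzero coefficient.

Fix $i$ and write $y=y_i$ and $F=F_i$. Each coefficient of $c$ is a rational function of $y$ of degree at most $0$, with poles only at prime factors $p$ of $b$. For such a $p$ we have $T_{(p)}=F[y]_{(p)}$; call this ring $R$. Choose $g$ as in the hypothesis, and let $p^s$ generate the same ideal of $R$ as $g$ modulo $\hbar$. Successive division in powers of $\hbar$ gives
$$p^s=qg+r,\qquad q\in R[[\hbar]],\quad r\in\hbar F[[\hbar]][y],\quad \deg_yr<\deg_yp^s.$$
Thus $Q_p=p^s-r$ is a nonzero element of $F[[\hbar]][y]$, and $Q_pc=q(gc)\in R[[\hbar]]$.

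Let $Q=\prod_pQ_p$. Each coefficient of $Qc$ has no finite pole and has degree at most $\deg_yQ$. Therefore $Qc\in F[[\hbar]][y]$. Since $i$ was arbitrary, Lemma 3.1 applies.
\end{proof}

\begin{thm}
Let $A$ be a quantized affine $n$-space, and let $S_\kk$ be the Poisson algebra attached to $A$. Then $U$ restricts to an isomorphism of fields over $\kk$
$$Z_p(\Fract S_\kk)\longrightarrow Z(\Fract A).$$
Every nonzero central element of $\Fract A$ is a quotient of two normal elements.
\end{thm}
\begin{proof}
Let $c=f/g$ be a nonzero rational Casimir, with $f,g$ coprime polynomials and $g$ a unit. The identity $g\{f,a\}=f\{g,a\}$ shows that $g$ is Poisson normal (compare \cite{LeTo}). Set $\lambda=\lambda_g$. By (2.2),
$$U(c)=\Phi_\lambda(f)*\Psi(g)^{-1},$$
and both $\Phi_\lambda(f)$ and $\Psi(g)$ lie in $A$ by Lemma 2.1(b). The denominator is normal and $U(c)$ is central, so the numerator is normal too. By Lemma 1.5 we have a field homomorphism as stated, and only surjectivity remains.

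Let $0\neq z\in Z(\Fract A)$. After scaling, $z=b^{-1}*a$ for units $a,b\in S_m[[\hbar]]$. By Lemma 1.5, $z=U(c)$ for a Casimir $c\in L[[\hbar]]$. We must show that $c$ is a rational function over $K$.

First we homogenize. Let $T=S[x_0]$ with $\deg x_0=1$, and define $\iota:L\to\Fract T$ by $\iota(x_i)=x_ix_0^{-d_i}$. Give $T[[\hbar]]$ the bracket for which $x_0$ is a Casimir and the bracket of $x_i$ and $x_j$ is $x_0^{d_i+d_j}\iota(\{x_i,x_j\})$. Its coefficients are polynomials by (1.1), so Sections 1 and 2 apply to it. It involves no derivative in $x_0$, and the graph formulas are invariant under rescaling the variables. Hence $\iota$ commutes with $*$ and $U$.

Set $c'=\iota(c)$ and $z'=\iota(z)=U(c')$. Then $c'$ is a Casimir and $z'$ is central. Moreover $z'=(b')^{-1}*a'$, where $a'=x_0^m\iota(a)$ and $b'=x_0^m\iota(b)$ lie in $T[[\hbar]]$. If $b_0$ is the reduction of $b'$, it follows that $z'$ and $c'$ lie in $T[b_0^{-1}][[\hbar]]$.

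Now let $\mathfrak p$ be a height one prime of $T$, set $R=T_{\mathfrak p}$, and consider
$$I=\{v\in R[[\hbar]]\mid z'*v\in R[[\hbar]]\}.$$
This is a two-sided ideal containing $b'$. Since $z'$ has no pole in $\hbar$, an element $v\in R[[\hbar]]$ lies in $I$ whenever $\hbar v$ does. The reduction of $I$ is a nonzero ideal of the discrete valuation ring $R$. Choose $G\in I$ lifting a generator of it. Successive approximation gives
$$I=R[[\hbar]]*G=G*R[[\hbar]].$$
Write $G=\Psi(g)$ and $\lambda=\lambda_g$. By (2.1), $\tau_\lambda(x_i)=G^{-1}*x_i*G\in R[[\hbar]]$ for all $i$. So $\Phi_\lambda$ maps $R[[\hbar]]$ onto itself by Lemma 2.1(a). Using (2.2), we obtain
$$g=\Phi_\lambda^{-1}(G)\in R[[\hbar]],\qquad c'g=\Phi_\lambda^{-1}(z'*G)\in R[[\hbar]].$$

Thus Lemma 3.2 applies, and $c'q=p$ for some $p,q\in T\otimes K$ with $q\neq0$. Since $c'$ has degree $0$, we may take $p$ and $q$ homogeneous of the same degree. Setting $x_0=1$ shows that $c\in K(x_1,\dots,x_n)$.
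\end{proof}

\begin{cor}
The center of $\Fract A$ is a finitely generated unirational extension of $\kk$. Its transcendence degree is at most $n-r$, where $r$ is the generic rank of the semiclassical limit.
\end{cor}
\begin{proof}
By Theorem 3.3 it is isomorphic to a subfield of $\kk(x_1,\dots,x_n)$. The differentials of Casimirs lie in the kernel of $\pi$, and the rank of $\pi$ is at least $r$.
\end{proof}

\section{Generic prime ideals and Poisson ideals}

Set $D=\Fract A$ and $Z=Z(D)$, and let $e$ be the transcendence degree of $Z$ over $\kk$. Choose generators $w_1,\dots,w_s$ of the field $Z_p(\Fract S_\kk)$ over $\kk$.

Let $k_0\subseteq\kk$ be a countable subfield containing the structure constants of $A$ in the monomial basis and the coefficients of $\pi$. We obtain $k_0$-forms $A^0$ of $A$ and $S^0$ of $S_\kk$. Set $D_0=\Fract A^0$ and $L_0=\Fract S^0$. Enlarge $k_0$ so that $w_i\in L_0$ and $U(w_i)\in D_0$ for all $i$.

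If $z\in Z(D_0)$, then $zq=p$ for some $p,q\in k_0(U(w))\otimes_{k_0}\kk$ with $q\neq0$, by Theorem 3.3. Applying a suitable $k_0$-linear functional on $\kk$ shows that $z\in k_0(U(w))$. In the same way $Z_p(L_0)=k_0(w)$. So $U$ identifies $Z_p(L_0)$ with $Z(D_0)$, and we write $Z_0$ for both. Set
$$\spec^\circ A=\{P\in\spec A\mid P\cap A^0=0\},\qquad
\pspec^\circ S_\kk=\{\mathfrak p\in\pspec S_\kk\mid \mathfrak p\cap S^0=0\}.$$
Each is the complement of countably many proper closed subsets.

\begin{lem}
Let $E$ be a commutative $Z_0$-algebra. Extension of ideals is a bijection from the ideals of $E$ onto the ideals of $D_0\otimes_{Z_0}E$, and onto the Poisson ideals of $L_0\otimes_{Z_0}E$. In both cases prime ideals correspond.
\end{lem}
\begin{proof}
This is the standard argument. Let $J$ be an ideal, respectively a Poisson ideal. After factoring out $J\cap E$, we may assume that $J\cap E=0$. If $J\neq0$, choose a nonzero element $\sum a_i\otimes e_i$ of $J$ of minimal length, with $a_1=1$. Its commutators with $D_0$, respectively its brackets with $L_0$, are shorter and hence vanish. So every $a_i$ lies in $Z_0$, a contradiction.

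The bijections preserve products, which settles primes for $D_0$. Since $Z_0$ is algebraically closed in $L_0$ and the characteristic is zero, $L_0\otimes_{Z_0}E'$ is a domain for every domain $E'$. This settles primes for $L_0$.
\end{proof}

\begin{thm}
For every quantized affine $n$-space $A$ there is a homeomorphism
$$\kappa:\pspec^\circ S_\kk\longrightarrow\spec^\circ A$$
such that $Z(\Fract(A/\kappa(\mathfrak p)))\cong Z_p(\Fract(S_\kk/\mathfrak p))$ for all $\mathfrak p$. In particular, $\kappa$ matches the rational ideals. If $\mathfrak p$ is rational, then
$$\operatorname{GKdim}A/\kappa(\mathfrak p)=\dim S_\kk/\mathfrak p=n-e.$$
\end{thm}
\begin{proof}
Set $E=Z_0\otimes_{k_0}\kk$. The Ore localization of $A$ at $A^0\setminus\{0\}$ is $D_0\otimes_{Z_0}E$, and the localization of $S_\kk$ at $S^0\setminus\{0\}$ is $L_0\otimes_{Z_0}E$. By Lemma 1.2, \cite[Theorems 10.18 and 10.20]{GoWa} and Lemma 4.1, both spaces are homeomorphic to $\spec E$. This defines $\kappa$.

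Let $Q\in\spec E$ correspond to $\mathfrak p$, and set $E'=\Fract(E/Q)$. The algebra $D_0\otimes_{Z_0}E'$ is a simple localization of $A/\kappa(\mathfrak p)$ with center $E'$. A central element of its quotient ring has a nonzero two-sided ideal of denominators, so it lies in $E'$. The same argument applies to the Poisson simple algebra $L_0\otimes_{Z_0}E'$. Hence both centers equal $E'$.

Suppose now that $E'=\kk$. Then $\dim S_\kk/\mathfrak p$ is the transcendence degree of $L_0$ over $Z_0$, which is $n-e$. The image of $A_m$ in $A/\kappa(\mathfrak p)$ has dimension
$$h(m)=\dim_{Z_0}Z_0A^0_m=\dim_ZZA_m.$$
We show that $h(m)$ grows like $m^{n-e}$.

The residue field of $Z$ for the $\hbar$-adic valuation is a subfield of $L$ of transcendence degree at most $e$. So some $n-e$ of the variables are algebraically independent over it. The monomials in these variables are $Z$-linearly independent in $D$, as one sees by normalizing a relation and reducing it. This gives the lower bound.

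For the upper bound, choose algebraically independent $z_1,\dots,z_e\in Z$. Choose $0\neq G\in A$ and $d$ such that $G$ and all $z_iG$ lie in $A_d$. If $a_1,\dots,a_{h(m)}\in A_m$ are $Z$-linearly independent, then the elements $a_jz^\alpha G^m$ with $|\alpha|\leq m$ are $\kk$-linearly independent in $A_{(d+1)m}$. Therefore $h(m)\binom{m+e}{e}=O(m^n)$.
\end{proof}

\begin{cor}
Let $X\subseteq\kk^n$ be the complement of the countably many hypersurfaces defined over $k_0$. For $p\in X$, let $\mathfrak p(p)$ be the largest Poisson ideal vanishing at $p$. Then $p\mapsto\kappa(\mathfrak p(p))$ is a topological quotient map from $X$ onto the space of rational ideals in $\spec^\circ A$.

This space contains every primitive ideal in $\spec^\circ A$. It consists of the primitive ideals if $A$ satisfies the Dixmier--Moeglin equivalence.
\end{cor}
\begin{proof}
The points of $X$ are the $k_0$-embeddings $L_0\to\kk$. The rational ideals correspond to the $k_0$-embeddings $\varphi:Z_0\to\kk$, that is, to their kernels $Q_\varphi\subseteq E$. By Lemma 4.1, the map in question is restriction from $L_0$ to $Z_0$, and it is continuous.

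Fix $\varphi$, and let $u$ be a nonzero element of the domain $L_0\otimes_{Z_0,\varphi}\kk$. It lies in $L_0\otimes_{Z_0}k_1$ for some countable field $k_1$ with $\varphi(Z_0)\subseteq k_1\subseteq\kk$. This countable domain embeds in $\kk$ over $k_1$, and the embedding is a point of $X$ over $\varphi$ at which $u\neq0$. So the fiber over $\varphi$ is nonempty, and its ideal is $L_0\otimes Q_\varphi$.

Let $Y$ be a set of embeddings whose preimage is closed in $X$. The ideal of this preimage is $L_0\otimes\bigcap_{\varphi\in Y}Q_\varphi$. If $Q_\psi$ contains this intersection, then the fiber over $\psi$ lies in the preimage, and so $\psi\in Y$. Hence $Y$ is closed.

Finally, $A$ is noetherian and has countable dimension over the uncountable field $\kk$. So it satisfies the Nullstellensatz, and its primitive ideals are rational \cite[II.7]{BrGo}.
\end{proof}

\begin{rem}
The countably many closed sets in Theorem 4.2 cannot be replaced by finitely many. Take $A=U(\mathfrak{sl}_2)\otimes\kk$. Its attached bracket is $\hbar$ times the Kirillov--Kostant bracket \cite[\S8.3]{Kon}.

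Every nonzero ideal of $A$ meets the center, so it annihilates only finitely many finite dimensional simple modules. Hence every nonempty open subset of $\spec A$ contains infinitely many points of height two. But $\pspec S_\kk$ has only one such point, the origin. Open sets are closed under passing to smaller primes, so heights can be computed inside them. Therefore no nonempty open subsets of the two spectra are homeomorphic.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Bon} A. I. Bondal, \emph{Non-commutative deformations and Poisson brackets on projective spaces}, Max-Planck-Institut preprint, 1993.

\bibitem{BrGo} K. A. Brown and K. R. Goodearl, \emph{Lectures on algebraic quantum groups}, Birkh\"auser, Basel, 2002.

\bibitem{BrGo2} K. A. Brown and K. R. Goodearl, \emph{Zariski topologies on stratified spectra of quantum algebras}, arXiv:1311.0271.

\bibitem{CaRo} D. Calaque and C. A. Rossi, \emph{Compatibility with cap-products in Tsygan's formality and homological Duflo isomorphism}, arXiv:0805.3444.

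\bibitem{CFT} A. S. Cattaneo, G. Felder and L. Tomassini, \emph{From local to global deformation quantization of Poisson manifolds}, arXiv:math/0012228.

\bibitem{Duf} M. Duflo, \emph{Op\'erateurs diff\'erentiels bi-invariants sur un groupe de Lie}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{10} (1977), 265--288.

\bibitem{Fry} S. Fryer, \emph{The prime spectrum of quantum $SL_3$ and the Poisson-prime spectrum of its semi-classical limit}, arXiv:1505.06627.

\bibitem{Good} K. R. Goodearl, \emph{Semiclassical limits of quantized coordinate rings}, arXiv:0812.1612.

\bibitem{GoLe1} K. R. Goodearl and E. S. Letzter, \emph{Quantum $n$-space as a quotient of classical $n$-space}, arXiv:math/9905055.

\bibitem{GoLe2} K. R. Goodearl and E. S. Letzter, \emph{Semiclassical limits of quantum affine spaces}, arXiv:0708.1091.

\bibitem{GoWa} K. R. Goodearl and R. B. Warfield, Jr., \emph{An introduction to noncommutative noetherian rings}, 2nd ed., Cambridge University Press, 2004.

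\bibitem{HiMa} H. Hironaka and H. Matsumura, \emph{Formal functions and formal embeddings}, J. Math. Soc. Japan \textbf{20} (1968), 52--82.

\bibitem{Kon} M. Kontsevich, \emph{Deformation quantization of Poisson manifolds}, Lett. Math. Phys. \textbf{66} (2003), 157--216.

\bibitem{LeTo} C. Lecoutre and L. Topley, \emph{On the semi-centre of a Poisson algebra}, arXiv:1707.09006.

\bibitem{MaTo} D. Manchon and C. Torossian, \emph{Cohomologie tangente et cup-produit pour la quantification de Kontsevich}, arXiv:math/0106205.

\bibitem{Mat} O. Mathieu, \emph{Bicontinuity of the Dixmier map}, J. Amer. Math. Soc. \textbf{4} (1991), 837--863.

\bibitem{Oh} S.-Q. Oh, \emph{Poisson structures of multi-parameter symplectic and Euclidean spaces}, arXiv preprint, 2003.

\bibitem{ReVe} R. Rentschler and M. Vergne, \emph{Sur le semi-centre du corps enveloppant d'une alg\`ebre de Lie}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{6} (1973), 389--405.

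\bibitem{Yak} M. Yakimov, \emph{On the spectra of quantum groups}, arXiv:1106.3821.

\end{thebibliography}

\end{document}
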